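\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\begin{document}
\begin{center}
{\large\bf Irreversibility from the wall in the thermodynamic limit}
\vskip 5mm
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

A fluid that is disturbed and then left in its vessel settles at the
temperature of the vessel, and the disturbance does not come back. De
Hemptinne [1] placed the cause at the walls. He distinguished a
conservative stage, which hides the initial conditions but permits
echoes, from a dissipative stage, in which exchanges with the wall
bring about equilibrium. His argument was heuristic.

To make a theorem of it, three words need a fixed meaning. By {\it
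equilibrium} we mean a Gibbs state at the wall temperature, including
all its spatial correlations. By {\it irreversibility} we mean that the
total time spent away from equilibrium is bounded. A statement is {\it
macroscopic} if its bounds are uniform in the number $N$ of particles
at fixed density.

Rigorous work has followed two lines. In the first, randomness acts
only at the boundary. Goldstein, Kipnis and Ianiro [2] proved
convergence to a unique stationary state for a fixed number of
particles with long-range repulsion. For a gas without interactions
the convergence is known to be algebraic [3,4]. These results give no
control of an interacting fluid as $N\to\infty$.

The second line treats infinite interacting systems. Fritz, Funaki and
Lebowitz [5] for crystals, and Liverani, Olla and Fritz [6,7] for
fluids, showed that translation invariant stationary states of finite
specific entropy are mixtures of Gibbs states. Their noise is
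conservative, but it acts throughout the bulk, so the motion is nowhere
Hamiltonian.

This paper treats an interacting fluid in the thermodynamic limit with
noise only in the wall. The vessel is a slab of any fixed depth, whose
area grows with $N$. Density and temperature are arbitrary, the pair
potential may be singular, and no ergodic hypothesis is made. We prove
that every observable departure from equilibrium forces the wall to
produce a definite amount of entropy per unit area within a definite
time, both independent of $N$. Irreversibility in the above sense
follows. To our knowledge no earlier result of this kind exists for an
interacting fluid with a Hamiltonian bulk.

Several ideas are borrowed. The use of an entropy budget in a large
system goes back to Holley [8] and to Guo, Papanicolaou and Varadhan
[9]. That Maxwellian velocities and the Liouville equation force Gibbs
statistics on the positions is classical; see [10,11]. Commutators were
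used in [12] to carry the effect of a heat bath along a finite chain.
A fluid has no fixed neighbours, and the forces of several particles
might cancel. The main new step excludes such cancellations and yields
a unique continuation theorem for equilibrium.

Section 2 describes the experiment and states the result. Section 3
treats the conservative part of the motion and Section 4 the
dissipative part. Section 5 combines them in the entropy balance.

\section{Joule experiment in a slab}

Let $d\ge2$. A position is $x=(\xi,y)$, with height $\xi\in\RR$ and
lateral coordinate $y\in(\RR/L\mathbb Z)^{d-1}$. The wall has area
$A=L^{d-1}$. We write $z=(x,v)$, and $u$ for the vertical component of
$v$. The particles have unit mass and energy
\begin{equation}
H_N=\sum_{i}\Big(\frac{|v_i|^2}2+U(\xi_i)\Big)+\sum_{i<j}V(x_i-x_j).
\end{equation}
With independent Brownian motions $B_i$ and wall temperature $1/\beta$,
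they move according to
\begin{equation}\label{sde}
\dd x_i=v_i\,\dd t,\qquad
\dd v_i=-\nabla_{x_i}H_N\,\dd t-\sigma(\xi_i)^2v_i\,\dd t
+\sqrt{2/\beta}\;\sigma(\xi_i)\,\dd B_i .
\end{equation}
We make three assumptions.

\begin{itemize}
\item[(W)] $U$ and $\sigma$ are smooth. The function $\sigma$ is bounded
and is nonzero at every $\xi<0$. Also $U\ge c\xi^2-C$ with $c>0$,
$|U'|\le C(1+|\xi|)$, and $U'\ge0$ for $\xi\ge0$.

\item[(V)] $V(x)=\Phi(|x|)$ has range
$R=\sup\{|x|:V(x)\ne0\}\in(0,\infty)$. It is either smooth, or smooth
off the origin with limit $+\infty$ there. It satisfies
$|x||\nabla V|\le C(1+V_+)$ and is superstable [13]: for some $c>0$ and
all finite configurations in $\RR^d$,
\begin{equation}\label{ss}
\sum_{i<j}V(x_i-x_j)\ge c\,\#\{i<j:|x_i-x_j|\le R\}-CN .
\end{equation}

\item[(P)] Either (a) $\Phi'\le0$, or (b) $U'(\xi)>0$ for all $\xi>0$.
\end{itemize}

The case of interest is $\sigma=0$ on $[0,\infty)$. A particle then
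feels friction and noise only while it penetrates the soft floor
$\xi<0$. Everywhere else, including the ceiling, the motion is
Newtonian. In case (a) the forces are repulsive, and $U$ may vanish on
an interval $[0,D]$ of any length. Case (b) allows attraction, for
instance a smoothly truncated Lennard-Jones potential in $d=2,3$, and
asks only for an arbitrarily weak gravity. We take $L>2R$. Applying
(\ref{ss}) to many periods shows that it also holds in the periodic
vessel.

Let $\mu\propto e^{-\beta H_N}$ be the canonical measure, and let $f_t$
be the density of the law at time $t$ with respect to $\mu$. Put
\begin{equation}
S(t)=\int f_t\ln f_t\,\dd\mu\ \ge0 .
\end{equation}
This is $\beta$ times the excess free energy. It is non-increasing, and
its decrease is the entropy produced in fluid and wall together. We
assume only that the initial state is extensive:
\begin{equation}\label{ext}
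N\le\kappa A,\qquad S(0)\le\kappa A,
\end{equation}
where $\kappa$ is any fixed number. Joule's initial state, the Gibbs
state of a shallower vessel at any temperature, is of this kind by the
estimates in the proof of Lemma 3.

Next we specify what is observed. Let $\Gamma$ be the space of counting
measures $\omega$ on $\RR^d\times\RR^d$ with finitely many particles
over each bounded set of positions. Convergence means convergence of
$\sum_{z\in\omega}\varphi(z)$ for every bounded continuous $\varphi$
with bounded support in $x$. This is a Polish space [14]. A
configuration is {\it simple} if its positions are distinct. Let
$\tau_y$ denote lateral translation, and let $\omega_t\in\Gamma$ be the
periodic extension of the configuration at time $t$. The {\it observed
state} is the random probability measure
\begin{equation}
\pi_t=\frac1A\int_{[0,L)^{d-1}}\delta_{\tau_y\omega_t}\,\dd y .
\end{equation}
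It records all local statistics of a single run, at every height.

A law on simple configurations is an {\it equilibrium state} (a
canonical Gibbs state [15]) if the following holds for every bounded
box $B$. Given the particles outside $B$ and the number inside, those
inside have density proportional to $e^{-\beta H}$, where $H$ includes
their interaction with the outside. Let $\mathcal G$ be the convex set
of laterally invariant equilibrium states. With the Prokhorov distance,
the departure from equilibrium is
\[
\Delta(t)=\EE\,{\rm dist}(\pi_t,\mathcal G).
\]

\begin{theorem}
Fix $d,\beta,U,\sigma,V$ satisfying {\rm(W), (V), (P)}, and
$\kappa,\varepsilon>0$. There are $\delta,s,L_0>0$ such that, for all
$L\ge L_0$, all $N$ and initial laws satisfying {\rm(\ref{ext})}, and
all $t\ge0$,
\begin{equation}\label{main}
\Delta(t)\ge\varepsilon\quad\Longrightarrow\quad
S(t)-S(t+s)\ge\delta A .
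\end{equation}
\end{theorem}

\begin{corollary}
The set $\{t\ge0:\Delta(t)\ge\varepsilon\}$ is covered by at most
$\kappa/\delta$ intervals of length $2s$, whatever $N$ is. Moreover,
every sequence of systems satisfying {\rm(\ref{ext})} with $L\to\infty$
has a subsequence along which
\[
\lim_{t\to\infty}\ \limsup_{L\to\infty}\ \Delta(t)=0 .
\]
\end{corollary}

\begin{proof}
By (\ref{ext}) and (\ref{main}), an $s$-separated family of times with
$\Delta\ge\varepsilon$ has at most $\kappa/\delta$ members. A maximal
family gives the covering. By Helly's theorem, $S(t)/A$ converges for
every $t$ along a subsequence. The limit is bounded and non-increasing,
so its decrease over $[t,t+s]$ is less than $\delta$ for large $t$. Now
apply (\ref{main}) for each $\varepsilon$.
\end{proof}

\section{Conservative motion}

This section concerns the infinite system. It shows that the
Hamiltonian motion carries equilibrium from the wall to every height.
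We use neither (P), nor superstability, nor the growth conditions, and
we do not need to construct an infinite dynamics.

Let $B$ be a bounded open box, and let $B^\circ$ consist of its points
at distance more than $R$ from its complement. A {\it screen} is a
smooth function $\theta:\RR^d\to[0,1]$ that vanishes on $B$ and equals
$1$ outside a bounded set. For $\omega'\in\Gamma$ put
\[
w=\prod_{z'\in\omega'}\theta(x'),\qquad
\dot w=\sum_{z'\in\omega'}v'\cdot\nabla_{x'}w,\qquad
F_i=-\sum_{z'\in\omega'}\nabla V(x_i-x').
\]
Both $w$ and $\dot w$ vanish if $\omega'$ has a particle in $B$. Let
$D_n$ be the set of ${\bf z}=(z_1,\dots,z_n)$ with distinct positions
in $B$. A {\it test function} is
\begin{equation}
G(\omega)=\sum_{\bf z}g({\bf z})\,w(\omega\setminus{\bf z}),
\qquad g\in C_c^\infty(D_n),\quad n\ge0 .
\end{equation}
The sum runs over ordered $n$-tuples of different particles of
$\omega$, which we call tagged.

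Let $\mathcal L_n$ be the generator of (\ref{sde}) for $n$ particles,
and let
$\mathcal A_n=\sum_i(v_i\cdot\nabla_{x_i}-\nabla_{x_i}H_n\cdot\nabla_{v_i})$
be its Hamiltonian part. The generator of the whole system acts by
\[
\mathcal LG=\sum_{\bf z}\Big(w\,\mathcal L_ng
+\sum_iwF_i\cdot\nabla_{v_i}g+\dot w\,g\Big).
\]
In a nonzero term the tagged particles are exactly those in $B$. So
there are at most $n!$ such terms, and the singularity of $V$ is never
approached. Hence $G$ is bounded, $G$ and $\mathcal LG$ are continuous,
and for some bounded set $B'$
\begin{equation}\label{LG}
|\mathcal LG|\le C+C\sum_{x\in B'}(1+|v|).
\end{equation}

A {\it solution} on a time interval of positive length is a measurable
family $\nu_t$ of laterally invariant laws on simple configurations
with two properties. First,
$\sup_t\nu_t\big(\sum_{x\in B}(1+|v|)\big)<\infty$ for every $B$.
Secondly, for all test functions and all times,
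\begin{equation}\label{weak}
\nu_t(G)-\nu_{t'}(G)=\int_{t'}^t\nu_r(\mathcal LG)\,\dd r .
\end{equation}
Its Campbell measure $\mathcal C$ describes one particle together with
the rest:
\[
\int\varphi(t,z,\omega')\,\dd\mathcal C
=\int\nu_t\Big(\sum_{z\in\omega}\varphi(t,z,\omega\setminus z)\Big)\dd t .
\]
Let $O\subset\RR^d$ be open and let $\mathcal E\subset\Gamma$ be an
event. We call the solution

\begin{itemize}
\item {\it Maxwellian} on $(O,\mathcal E)$ if, for $\mathcal C$
restricted to $x\in O$, $\omega'\in\mathcal E$, the law of $v$ given
$(t,x,\omega')$ has density proportional to $e^{-\beta|v|^2/2}$;

\item {\it thermal} on $(O,\mathcal E)$ if, for every bounded box
$K\subset O$ and for $\mathcal C$ restricted to $x\in K$,
$\omega'\in\mathcal E$, the law of $z$ given $(t,\omega')$ has density
proportional to $e^{-\beta e(z|\omega')}$, where
\[
e(z|\omega')=\tfrac12|v|^2+U(\xi)+\sum_{z'\in\omega'}V(x-x').
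\]
\end{itemize}

\begin{theorem}
A solution that is Maxwellian on $(\{\sigma\ne0\},\Gamma)$ has, at
every time, the form
\[
\nu_t=\nu^{\rm eq}+\nu_t^{\rm dry}.
\]
Here $\nu^{\rm eq}$ is a nonnegative multiple of an element of
$\mathcal G$ and does not depend on $t$. The positive measure
$\nu_t^{\rm dry}$ is carried by configurations with no particle in
$\xi<0$.
\end{theorem}

The proof rests on the following independence property of the forces.

\begin{lemma}
Let $x_2,\dots,x_n$ be distinct, and let the open set $K$ meet the
sphere $|x-x_2|=R$. If vectors $a_j\in\RR^d$ satisfy
$\sum_jD^2V(x-x_j)\,a_j=0$ for all $x\in K\setminus\{x_2,\dots,x_n\}$,
then $a_2=0$.
\end{lemma}

\begin{proof}
We use two facts about the analytic wave front set $WF_A$ [16, Theorems
8.6.1 and 8.5.6].

(i) If $Pf=0$ for a differential operator $P$ with analytic
coefficients, then $WF_A(f)$ lies in the characteristic set of $P$.

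(ii) If a real analytic function $\phi$ attains its maximum over
${\rm supp}\,f$ at $p$, and $\nabla\phi(p)\ne0$, then
$(p,\nabla\phi(p))\in WF_A(f)$.

Since $d\ge2$, we can choose $p\in K$ on the sphere and off all the
lines joining $x_2$ to the other $x_j$. Put
$f_j(x)=a_j\cdot\nabla V(x-x_j)$. By hypothesis $\sum_jf_j$ is constant
near $p$.

The function $V(\cdot-x_j)$ is annihilated by the generators of
rotations about $x_j$. By (i), its wave front set over $p$ contains
only multiples of $p-x_j$. The same then holds for its derivative
$f_j$. So $(p,p-x_2)$ lies in no $WF_A(f_j)$ with $j\ge3$, and
therefore not in $WF_A(f_2)$.

But $f_2$ vanishes outside the sphere. By (ii) with $\phi=|x-x_2|^2$,
it vanishes near $p$. There are radii $r$ arbitrarily close to $R$ with
$\Phi'(r)\neq0$. For such a radius $a_2\cdot(x-x_2)=0$ on an open piece
of the sphere $|x-x_2|=r$. Hence $a_2=0$.
\end{proof}

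\begin{proof}[Proof of Theorem 2]
Let $\mathcal W$ be the event that infinitely many particles lie in
$\xi<0$. It is unaffected by changing finitely many particles. By
lateral invariance and Poincar\'e recurrence, almost every
configuration with at least one particle in $\xi<0$ belongs to
$\mathcal W$. So the restriction of $\nu_t$ to the complement of
$\mathcal W$ can serve as $\nu_t^{\rm dry}$.

For $a=w$, $\dot w$ or $wF_i$, define a locally finite measure $h[a]$
in $(t,{\bf z})$, ${\bf z}\in D_n$, by
\[
\int\varphi\,\dd h[a]=\int\nu_t\Big(\sum_{\bf z}\varphi(t,{\bf z})\,
e^{\beta H_n({\bf z})}\,a\Big)\dd t ,
\]
where $a$ is evaluated at $\omega'=\omega\setminus{\bf z}$. The
friction and noise terms of (\ref{weak}) integrate to zero, because
velocities are Maxwellian wherever $\sigma\ne0$. Since
$\mathcal A_nH_n=0$, what remains is the distributional equation
\begin{equation}\label{pde}
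(\partial_t+\mathcal A_n)\,h[w]
=h[\dot w]-\sum_i(\nabla_{v_i}-\beta v_i)\cdot h[wF_i].
\end{equation}

We shall repeatedly {\it remove the screen}, in the following sense.
Take boxes whose boundary almost surely holds no particle; this
excludes only countably many positions of each face. Let $\theta$
increase to the indicator of the complement of $\overline B$. Then
$e^{-\beta H_n}h[w]/n!$ increases to $\dd t$ times the law of the
randomly labelled particles in $B$, on the event that there are exactly
$n$. Suppose a conditional law for one tagged particle has been found
for all $n$ and $\theta$. It then holds under $\mathcal C$ when we
condition on the part of $\omega'$ in $B$. Letting $B\uparrow\RR^d$, a
monotone class argument gives it conditionally on all of $\omega'$.

In Steps 1 and 2, let $O=\{\xi<\ell\}$ with $\ell\ge0$, let
$K=O\cap B^\circ$, and work on the open set
\[
\Omega=\{{\bf z}\in D_n:\ x_1\in K,\ \ \xi_j<0\hbox{ for some }j\ge2\}.
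\]
Only configurations in $\mathcal W$ contribute on $\Omega$. Also
$wF_1=0$ there, because $x_1$ is out of range of all untagged
particles.

\medskip\noindent
{\it Step 1. Maxwellian on $(O,\mathcal W)$ implies thermal on
$(O,\mathcal W)$.}

The hypothesis gives $\nabla_{v_1}h[a]=0$ on $\Omega$ for each $a$.
Apply $\nabla_{v_1}$ to (\ref{pde}). Since
$[\nabla_{v_1},\mathcal A_n]=\nabla_{x_1}$, we get
$\nabla_{x_1}h[w]=0$. For fixed values of the other variables, $z_1$
ranges over the connected set
$(K\setminus\{x_2,\dots,x_n\})\times\RR^d$. Hence
\begin{equation}\label{prod}
h[w]=\dd z_1\otimes q(\dd t,\dd z_2,\dots,\dd z_n)\quad\hbox{on }\Omega
\end{equation}
for some measure $q$. When $x_1\in B^\circ$ and all particles in $B$
are tagged, the part of $H_n$ that depends on $z_1$ is
$e(z_1|\omega\setminus z_1)$. Removing the screen proves the claim.

\medskip\noindent
{\it Step 2. Thermal on $(O,\mathcal W)$ implies Maxwellian on
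$(\{\xi<\ell+R\},\mathcal W)$.}

By the hypothesis and the last remark on $H_n$, each of $h[w]$,
$h[\dot w]$ and $h[wF_i]$ has the product form (\ref{prod}) on
$\Omega$. The only dependence on $x_1$ left in (\ref{pde}) is therefore
in the term $\sum_{j\ge2}\nabla V(x_1-x_j)\cdot\nabla_{v_j}h[w]$.
Differentiating in $x_1$ gives, for every $x\in K$ and on the set where
all $x_j\ne x$,
\begin{equation}\label{hess}
\sum_{j\ge2}D^2V(x-x_j)\,\nabla_{v_j}q=0 .
\end{equation}

Disintegrate $q$ over $(t,x_2,\dots,x_n)$, and use (\ref{hess}) for a
countable dense set of $x$. Almost every conditional measure of
$(v_2,\dots,v_n)$ is then invariant under translation by the span of
the vectors
\[
\big(D^2V(x-x_j)\,b\big)_{j\ge2},\qquad
b\in\RR^d,\quad x\in K\setminus\{x_2,\dots,x_n\}.
\]
Suppose the sphere of radius $R$ about $x_2$ meets $K$. By Lemma 1,
every vector orthogonal to this span has $a_2=0$. The span therefore
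contains all translations of $v_2$ alone. After multiplication by
$e^{-\beta H_n}$, this says that $v_2$ is Maxwellian given all the
other variables.

If $\xi_2<\ell+R$, the lowest point of the sphere lies in $K$ once $B$
is large. On $\mathcal W$, a large $B^\circ$ also contains two further
particles in $\xi<0$, which can play the roles of $z_1$ and $z_j$ in
$\Omega$. Removing the screen proves the claim.

\medskip\noindent
{\it Step 3. The Gibbs property.}

The solution is Maxwellian on $(\{\xi<0\},\mathcal W)$ by assumption.
Alternating Steps 1 and 2 shows that it is thermal on
$(\RR^d,\mathcal W)$. For almost every $t$, condition
$\nu_t|_{\mathcal W}$ on the particles outside a box and on the number
$n$ inside, and label the latter at random. The resulting law is
invariant under resampling any one particle from its Boltzmann
distribution given the others.

The $n$ resamplings in succession have a transition density that is
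positive almost everywhere. They therefore have only one invariant
probability, which is the Gibbs law. Using a sequence of boxes that
exhausts $\RR^d$, we find that $\nu_t|_{\mathcal W}$ is a multiple of
an element of $\mathcal G$ for almost every $t$.

\medskip\noindent
{\it Step 4. Independence of time.}

Consider the open set where some tagged particle lies in $\xi<0$. By
Step 3, all velocities there are independent and Maxwellian given the
positions. So $h[\dot w]=0$, while $h[w]$ and $h[wF_i]$ do not depend
on the velocities. Equation (\ref{pde}) becomes
\[
\partial_th[w]+\sum_iv_i\cdot\big(\nabla_{x_i}h[w]-\beta h[wF_i]\big)=0 .
\]
Its part even in the velocities is $\partial_th[w]=0$. By (\ref{weak}),
$\nu_t(G)$ is continuous in $t$, so it is constant whenever $g$ is
supported in this set. Removing the screen shows that
$\nu_t|_{\mathcal W}$ is the same for every $t$. This measure is
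$\nu^{\rm eq}$.
\end{proof}

\section{Dissipation at the wall}

We return to the finite system. The sublevel sets of $H_N$ are compact
and $\mathcal L_NH_N\le CN$, so (\ref{sde}) has global solutions. The
first lemma says that small entropy production makes the velocities in
the wall nearly Maxwellian.

\begin{lemma}
Let $b_i(t,z_1,\dots,z_N)\in\RR^d$ be bounded and measurable, $C^1$ in
$v_i$ with bounded derivative, and zero for large $|v_i|$. If
$S(0)<\infty$, then $S$ is non-increasing and
\begin{equation}\label{diss}
\Big|\int_0^s\!\EE\sum_i\sigma(\xi_i)(\nabla_{v_i}-\beta v_i)\cdot b_i\,\dd t\Big|^2
\le\beta\,\big(S(0)-S(s)\big)\int_0^s\!\EE\sum_i|b_i|^2\,\dd t .
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta=\zeta(H_N)\in[0,1]$ be a smooth cutoff, equal to $1$ for
$H_N\le m$ and to $0$ for $H_N\ge2m$, with $|\zeta'|\le C/m$. Consider
the generator
\[
\zeta\mathcal A_N+\beta^{-1}\sum_i(\nabla_{v_i}-\beta v_i)\cdot
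\zeta^2\sigma(\xi_i)^2\,\nabla_{v_i}.
\]
Its coefficients are smooth and compactly supported. In $L^2(\mu)$ the
first term is antisymmetric and the second symmetric.

Suppose first that $f_0$ is smooth, positive, and constant outside a
compact set. The density $f_t$ of the modified process keeps these
properties, and differentiation gives
\[
-\frac{\dd}{\dd t}\int f_t\ln f_t\,\dd\mu
=\frac1\beta\sum_i\int\zeta^2\sigma(\xi_i)^2
\frac{|\nabla_{v_i}f_t|^2}{f_t}\,\dd\mu .
\]
Integration by parts in $v_i$ and the Cauchy--Schwarz inequality give
(\ref{diss}) for this process, with $\zeta b_i$ in place of $b_i$ on
the left.

As $m\to\infty$ the laws converge in total variation, since there is no
explosion. The expectations converge and $S(s)$ is lower
semicontinuous, so (\ref{diss}) and $S(s)\le S(0)$ follow. The same
argument extends them to any $f_0$ of finite entropy, approximated in
$L^1(\mu)$ and in entropy by truncation and smoothing. The Markov
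property gives monotonicity at all times.
\end{proof}

The second lemma rules out concentration of the particles. Let
$\lambda$ be the one-particle probability proportional to
$e^{-\beta(|v|^2/2+U)}$. From now on, constants may depend on $\kappa$
but not on $L$, $N$, $t$ or the initial law.

\begin{lemma}
Assume {\rm(\ref{ext})}. Let $Y$ be a Borel set of values of $(\xi,v)$
with $0<\lambda(Y)<1$. For $0<r<1$, let $N_r$ be the number of $i$ with
$|x_i-x_j|<r$ for some $j<i$. At every time,
\begin{equation}\label{energy}
\EE\Big[\sum_i(\xi_i^2+|v_i|^2)
+\sum_{i<j,\ |x_i-x_j|\le R}\big(1+V_+(x_i-x_j)\big)\Big]\le CA,
\end{equation}
\begin{equation}\label{small}
\EE\sum_i1_Y(\xi_i,v_i)\le\frac{CA}{\ln(1/\lambda(Y))},\qquad
\EE N_r\le\frac{CA}{\ln(1/r)} .
\end{equation}
\end{lemma}

\begin{proof}
Write $\mu=Z^{-1}e^{-\beta\sum V}\lambda^{\otimes N}$. The position
density of $\lambda$ is at most $C/A$. So under $\lambda^{\otimes N}$
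each particle, given the earlier ones, falls within distance $r$ of one
of them with probability at most $Cr^d$. For a small fixed $r_0$, all
distances are therefore at least $r_0$ with probability at least
$2^{-N}$. On this event $\sum V\le CN$. Thus $Z\ge e^{-CN}$, and
(\ref{ss}) gives
\[
\mu\le e^{CN}\lambda^{\otimes N},\qquad \mu(e^{\beta H_N/2})\le e^{CN}.
\]

Now use the entropy inequality $\EE X\le S(t)+\ln\mu(e^X)$. The choice
$X=\beta H_N/2$ gives $\EE H_N\le CA$. This implies (\ref{energy}) by
(W), (\ref{ss}) and the fact that $V$ is bounded below. For
(\ref{small}), take $X=\alpha\sum_i1_Y$ with $e^\alpha=1/\lambda(Y)$,
and then $X=\alpha N_r$ with $e^\alpha=1/r$. In the first case
$\lambda^{\otimes N}(e^X)\le2^N$. In the second it is at most
$(1+Cr^{d-1})^N$.
\end{proof}

\section{The Entropy}

We now prove Theorem 1. Condition (\ref{ext}) persists in time, so it
suffices to take $t=0$. If the theorem fails, there are systems indexed
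by $k$, with $L_k\to\infty$, such that
\begin{equation}\label{contra}
\Delta_k(0)\ge\varepsilon,\qquad S_k(0)-S_k(k)\le A_k/k .
\end{equation}
We may assume that $N_k/A_k$ converges to some $\rho$. Put
$\nu^k_t=\EE\,\pi^k_t$.

\medskip\noindent
{\it Step 1. The limit is a solution.}

Let $n_B$ be the number of particles in a bounded box $B$. Dividing $B$
into cubes of diameter less than $R$, we get from (\ref{energy})
\begin{equation}\label{local}
\nu_t^k\Big(n_B^2+\sum_{x\in B}|v|^2\Big)\le C_B .
\end{equation}
Hence the closure $\mathcal K$ of the family $\{\nu_t^k\}$ is compact.
The event that $B$ contains two particles at distance less than $r$ is
open, and by (\ref{small}) its probability is at most $C_B/\ln(1/r)$.
So all laws in $\mathcal K$ are carried by simple configurations.

By the Cauchy--Schwarz and Young inequalities,
\[
\Big(\sum_{x\in B}|v|\Big)^{4/3}\le n_B^2+\sum_{x\in B}|v|^2 .
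\]
The right side of (\ref{LG}) is thus uniformly integrable.

For each test function $G$ and all large $k$, It\^o's formula gives
(\ref{weak}) for $\nu^k_t$. The functions $t\mapsto\nu_t^k(G)$ are
therefore uniformly Lipschitz. Test functions separate the points of
$\mathcal K$, as one sees by removing the screen. Since $\mathcal K$ is
a compact metric space, countably many of them determine its topology.
By the Arzel\`a--Ascoli theorem, along a subsequence $\nu_t^k\to\nu_t$
for every $t\ge0$. Uniform integrability shows that $\nu_t$ is a
solution on $[0,\infty)$.

\medskip\noindent
{\it Step 2. The limit is Maxwellian in the wall.}

Take $\eta\in C_c(0,\infty)$, a vector field
$\varphi\in C_c^\infty(\RR^{2d};\RR^d)$, and a bounded continuous
function $a$ of the particles in a bounded region. Apply Lemma 2 on
$[0,k]$ with
\[
b_i=\eta(t)\int_{\RR^{d-1}}\varphi(\tau_yz_i)\,
a\big(\tau_y(\omega\setminus z_i)\big)\,\dd y .
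\]
These fields are bounded uniformly in $k$. For large $k$, the factor
$a$ sees no periodic image of particle $i$ when $\varphi\ne0$, so it
does not depend on $v_i$. Dividing (\ref{diss}) by $A_k^2$ and using
(\ref{contra}) gives
\[
\Big|\int\eta(t)\,\sigma(\xi)\,(\nabla_v-\beta v)\cdot\varphi(z)\;
a(\omega')\,\dd\mathcal C^k\Big|^2\le\frac Ck ,
\]
where $\mathcal C^k$ is the Campbell measure of $\nu^k_t$. By
(\ref{local}) the integral converges to the one for $\mathcal C$, which
therefore vanishes.

It follows that, where $\sigma\ne0$, the conditional law $M$ of $v$
satisfies $(\nabla_v+\beta v)M=0$. So $M$ is Maxwellian, and Theorem 2
gives $\nu_t=\nu^{\rm eq}+\nu_t^{\rm dry}$.

\medskip\noindent
{\it Step 3. The fluid cannot avoid the wall.}

Fix $\chi\in C_c^\infty(\RR^{d-1})$ with $\chi\ge0$ and $\int\chi=1$.
For a one-particle function $\varphi(\xi,v)$ and a symmetric, laterally
invariant pair function $J$, define the averages per unit area
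\[
\langle\varphi\rangle_\nu=\nu\Big(\sum_i\chi(y_i)\varphi(\xi_i,v_i)\Big),\qquad
\langle J\rangle_\nu=\frac12\nu\Big(\sum_{i\ne j}\chi(y_i)J(x_i,x_j)\Big).
\]
By (\ref{energy}) and (\ref{local}), $\langle\varphi\rangle$ passes to
the limit if $\varphi$ is continuous and of at most linear growth.
Averages of nonnegative lower semicontinuous functions can only
decrease in the limit. This has three consequences.

\begin{itemize}
\item We have $\langle1\rangle_{\nu_t}=\rho$, so
$\rho^{\rm dry}=\langle1\rangle_{\nu_t^{\rm dry}}$ does not depend on $t$.
\item The bound (\ref{energy}) holds per unit area for $\nu_t$, with
pairs at distance less than $R$.
\item For open $Y$, and then for Borel $Y$ by outer regularity,
\begin{equation}\label{ac}
\langle1_Y\rangle_{\nu_t}\le C/\ln(1/\lambda(Y)).
\end{equation}
\end{itemize}

We show that $\rho^{\rm dry}=0$ by a virial argument. Let
$\psi(\xi)=\arctan\xi-2$ in case (a) of (P), and $\psi=-1$ in case (b).
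Put
\[
p=\psi'u^2-\psi U',\qquad
J(x,x')=-\big(\psi(\xi)-\psi(\xi')\big)\,\partial_\xi V(x-x'),
\]
with $J=0$ on the diagonal. In both cases $J\ge0$. On $\xi\ge0$ the
function $p$ is nonnegative, and it is positive almost everywhere.

It\^o's formula for $\sum_i\psi(\xi_i)u_i$ gives
\[
\int_0^T\big(\langle p\rangle+\langle J\rangle
-\langle\sigma^2\psi u\rangle\big)_{\nu_t^k}\,\dd t
=\langle\psi u\rangle_{\nu^k_T}-\langle\psi u\rangle_{\nu^k_0}\le C .
\]
All terms are integrable by (\ref{energy}), since
$J\le C|x-x'||\nabla V|$. Let $k\to\infty$, using Fatou's lemma for
$\psi'u^2$ and $J$. The friction term vanishes in the limit by Step 2.
Thus
\begin{equation}\label{virial}
\int_0^T\big(\langle p\rangle+\langle J\rangle\big)_{\nu_t}\,\dd t\le C
\qquad\hbox{for all }T .
\end{equation}

The part $\nu^{\rm eq}$ contributes nothing to (\ref{virial}). To see
this, let $X$ be a smooth vector field compactly supported in a box.
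Move the positions along $X$ in the conditional Gibbs integral for that
box, and differentiate. This yields
\begin{multline*}
\nu^{\rm eq}\Big(\sum_i\big(\beta^{-1}{\rm div}X-X\cdot\nabla U\big)(x_i)\\
-\sum_{i<j}\nabla V(x_i-x_j)\cdot\big(X(x_i)-X(x_j)\big)\Big)=0 .
\end{multline*}
Each pair term is bounded by $C(1+V_+)$ and vanishes at distances
$\ge R$, which justifies both the differentiation and the expectation.

Take $X$ vertical, with component $\psi(\xi)\zeta(\xi/m)\chi(y)$, where
$\zeta$ is a smooth cutoff equal to $1$ near $0$. Let $m\to\infty$ by
dominated convergence. By lateral invariance we may integrate over
$y_i$ with $y_i-y_j$ fixed, which turns the pair term into
$\langle J\rangle$. Since the velocities are Maxwellian,
$\beta^{-1}\langle\psi'\rangle=\langle\psi'u^2\rangle$. Hence
$(\langle p\rangle+\langle J\rangle)_{\nu^{\rm eq}}=0$.

Therefore $\int_0^\infty\langle p\rangle_{\nu_t^{\rm dry}}\,\dd t\le C$.
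Suppose $\rho^{\rm dry}>0$. The $\lambda$-measure of
$Y=\{\xi\ge0,\ p<\alpha\}$ tends to zero with $\alpha$. By (\ref{ac}),
some $\alpha>0$ gives $\langle1_Y\rangle_{\nu_t}\le\rho^{\rm dry}/2$ for
all $t$. Then
$\langle p\rangle_{\nu_t^{\rm dry}}\ge\alpha\rho^{\rm dry}/2$ for all
$t$, a contradiction.

So $\rho^{\rm dry}=0$, and $\nu_t^{\rm dry}$ is carried by the empty
configuration. That configuration trivially satisfies the Gibbs
condition. We conclude that $\nu_0\in\mathcal G$.

\medskip\noindent
{\it Step 4. From the mean to a single run.}

The means of the random measures $\pi_0^k$ are tight. Along a
subsequence, $\pi_0^k$ therefore converges in law to a random,
laterally invariant measure $\pi$ with mean $\nu_0$. We check that
$\pi\in\mathcal G$ almost surely.

Let $B$ be a box and $f$ a bounded local function. Let $Q$ be $f$ minus
its conditional Gibbs average in $B$. Then $Q$ is bounded and local.
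Let $\overline Q$ be the upper limit of its averages over lateral
translations in growing cubes. Changing the particles in $B$ does not
change $\overline Q$, so the Gibbs property gives
$\nu_0(Q\overline Q)=0$. By the ergodic theorem
$\nu_0(Q\overline Q)=\nu_0(\overline Q^2)$.

Thus $\overline Q=0$ almost everywhere for $\nu_0$, and
$\pi(Q)=\pi(\overline Q)=0$ almost surely. Countably many pairs $(B,f)$
characterize $\mathcal G$, so $\pi\in\mathcal G$ almost surely. The
distance to $\mathcal G$ is bounded and continuous, hence
$\Delta_k(0)\to0$. This contradicts (\ref{contra}) and proves
Theorem~1. \qed

\section{Conclusions}

One thermal wall suffices to bring an interacting fluid in a slab to
equilibrium at every height. Echoes of a given strength are confined to
boundedly many episodes of bounded length, and the bounds do not depend
on the number of particles. This holds at all densities and
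temperatures, whether or not the Gibbs state is unique.

The two mechanisms distinguished in [1] have separate roles. The wall
produces all the entropy, while the pair forces transmit equilibrium
from one layer to the next. They are essential for Theorem 2. If $V=0$
and $U'=\sigma=0$ on $[0,D]$, add to the equilibrium gas an independent
Poisson beam moving parallel to the wall inside the vessel. The result
is stationary and Maxwellian in the wall, but is not an equilibrium
state.

The result has definite limits. The constants $\delta$ and $s$ come
from compactness and depend on the depth of the vessel, so the
exponential law proposed in [1] is not obtained. The conclusion
concerns local statistics: it does not assert that $S(t)/A$ tends to
zero, and it allows distant parts of the slab to be in equilibrium at
different densities. Hard spheres and sharp diffusely reflecting walls
are not covered. Finally, the theorem shows that contact with a wall is
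sufficient for irreversibility. It does not decide whether an isolated
fluid can relax locally without it.

\end{document}
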